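\documentclass[letterpaper,12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\TT}{\mathcal T}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathfrak B}
\newcommand{\PP}{\mathfrak P}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\left\langle #1\right\rangle}

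\begin{document}
\title{Open $\CP^{2m-1}$ descendent theory in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct equivariant open descendent invariants of $(\CP^n,\RP^n)$ for all odd $n$ and all genera, with arbitrary interior insertions and with point constraints on the boundary. We prove a closed formula for all of them: their generating series is a Laplace transform of a wave function of the closed theory of $\CP^n$. In genus $0$ the primary invariants are those of Solomon and Tukachinsky.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
The closed Gromov-Witten theory of projective space is known in every genus, since virtual localization \cite{GP} reduces it to Hodge integrals. The open theory, in which the domain has a boundary mapped to a Lagrangian, is far less developed. Its moduli spaces have faces of real codimension $1$, and an integral is not an invariant until these faces have been dealt with.

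For a point target, the open descendent theory was initiated in \cite{PST}. Its generating series is an integral transform of the wave function of the Witten-Kontsevich tau function \cite{Bu,BT}. Buryak, Netser Zernik, Pandharipande and Tessler \cite{BNPT} took the next step by defining and computing the stationary disk invariants of $(\CP^1,\RP^1)$. They also proposed a formula in higher genus, studied further in \cite{YZ}. They conjectured that it has a geometric origin, and hence vanishes when the degree of the integrand is below the dimension.

In higher dimensions, genus $0$ invariants of $(\CP^n,\RP^n)$ are available \cite{We,ST,NZ}. In higher genus there are the fixed-point integrals of \cite{KL,Liu}, which are rational functions of the torus weights, and the counts of real curves of \cite{GZ}. There are also constructions for Calabi-Yau threefolds \cite{Ia,ES}, chain-level foundations \cite{HH}, and algebraically defined candidates for open descendent potentials \cite{ABB}. The survey \cite{GKT} describes how little is known, or even conjectured, about the higher genus open invariants themselves.

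In this paper we define and solve the open descendent theory of
$$(X,L)=(\CP^n,\RP^n),\qquad n=2m-1,$$
in all genera and for all $m\geq1$. As in \cite{PST}, the invariants are indexed by the genus of the doubled surface. We do not refine them by the number of boundary components, and we do not treat even $n$.

\subsection{General notations}
Let $V=\C^m$, viewed as a real vector space, and put $X=\mathbb P(V\otimes_\R\C)$ and $L=\mathbb P_\R(V)$. The torus $T=(S^1)^m$ acts on $V$ with weights $w_1,\dots,w_m$. We write
$$e=w_1\cdots w_m$$
for the Euler class of $V$, and $H$ for the equivariant hyperplane class of $X$. The fixed points $p_\alpha\in X$ are labeled by $\alpha=H|_{p_\alpha}\in\{\pm w_1,\dots,\pm w_m\}$. None of them lies on $L$. The tangent weights at $p_\alpha$ are the $\alpha-\beta$ with $\beta\ne\alpha$, and the class of $p_\alpha$ is $\phi_\alpha=\prod_{\beta\neq\alpha}(H-\beta)$.

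The \emph{genus} and \emph{degree} of a map from a surface with boundary are those of its double. Descendent insertions are collected in a series $t=t(z)=\sum_{a\ge0}t_az^a$ with $t_a\in H^*_T(X)$.

\subsection{Open Gromov-Witten theory of $(\CP^n,\RP^n)$ in all genera}
A map to $(X,L)$ is a real line bundle $\LL$ on the doubled curve together with a real section $f$ of $\LL\otimes V$. At a boundary node with branches $x,y$, the gluing condition is a linear equation
$$\lambda_xf(x)+\lambda_yf(y)=0,$$
where $\lambda_x,\lambda_y$ are covectors taken up to a common scale. We regard such a pair as a point at infinity in the plane of covectors, and continue the moduli space into this plane. When $\lambda_x$ reaches zero, the point $x$ is no longer constrained, and we let it move into the interior of the surface. Contracted boundaries are treated similarly. After finitely many steps all boundary faces cancel.

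Moving a boundary point into the interior is the \emph{point insertion} of Tessler and Zhao \cite{TZ1}. They sketch in \cite[\S8]{TZ2} how it should apply in the presence of a target.

In Section \ref{sec:moduli} we construct a virtual integration map on the resulting moduli space $\MM_{g,k,l}(d)$, and define
\begin{equation}\label{eq:inv}
\br{\prod_{i=1}^l\tau_{a_i}(\gamma_i)\,\sigma^k}_{g,d}=\int_{\MM_{g,k,l}(d)}\prod_{i=1}^l\psi_i^{a_i}\ev_i^*\gamma_i,\qquad\gamma_i\in H^*_T(X;\Q).
\end{equation}
Here $\sigma^k$ stands for $k$ boundary markings constrained to points of $L$. Throughout we exclude the case $(g,k,l)=(1,0,0)$ of annuli with no markings.

\begin{thm}\label{thm:poly}
The integral \eqref{eq:inv} is independent of the choices made in its definition. If $\gamma_i$ has cohomological degree $2c_i$, it is a homogeneous element of $\Q[w_1,\dots,w_m]$ of degree
$$\sum_i(a_i+c_i)-\tfrac12\big((n-3)(1-g)+(n+1)d+2l-(n-1)k\big).$$
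In particular, it vanishes when this degree is negative, and is a rational number when this degree is zero.
\end{thm}

\subsection{Equivariant localization formula}
Let $\br{\cdots}^c_{g,d}$ denote the closed equivariant invariants of $X$. We use the signed potential
$$F^c(t)=\sum_{g,d,l}(-1)^{(m-1)(g-1)+md}\,\frac{\eps^{2g-2}q^{2d}}{l!}\br{t(\psi),\dots,t(\psi)}^c_{g,d}.$$
For $\alpha=\pm w_i$ and $d\geq1$, define the \emph{disk factor}
\begin{equation}\label{eq:disk}
D_{\alpha,d}=\frac{2w_i}{d^2}\prod_{\substack{1\le j\le m,\ 0\le r\le d\\(j,r)\neq(i,d)}}\Big(w_j+\frac{d-2r}{d}\,w_i\Big)^{-1}.
\end{equation}
With the abbreviation $\omega=2\alpha/d$, put
\begin{equation}\label{eq:b}
b(z)=\frac{e}{2H}+(-1)^{m-1}\sum_{\alpha,d}q^dD_{\alpha,d}\,\frac{\phi_\alpha}{\omega(\omega-z)},\qquad W(t)=F^c(t+\eps b)-F^c(t).
\end{equation}
A correlator containing $\phi_\alpha/(\omega-\psi)$ is evaluated by localization. Only fixed loci with that marking over $p_\alpha$ are counted, and on these $\omega-\psi$ is invertible. The series $W$ includes the customary unstable terms
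\begin{equation}\label{eq:unstable}
\br{\frac{\phi_\alpha}{\omega-\psi}}^c_{0,0}=\omega,\qquad\br{\frac{\phi_\alpha}{\omega-\psi},\,y(\psi)}^c_{0,0}=y|_{p_\alpha}(-\omega).
\end{equation}
Thus $\exp W$ is a \emph{wave function}: the ratio of a shifted closed partition function to the unshifted one. The open potential is
$$F^o(t,s)=\sum_{g,d,k,l}\frac{\eps^{g-1}q^ds^k}{k!\,l!}\br{t(\psi)^l\sigma^k}_{g,d}.$$

Our main result is the following.

\begin{thm}\label{thm:main}
Apart from the excluded terms with $(g,k,l)=(1,0,0)$,
\begin{equation}\label{eq:main}
F^o(t,s)=\log\left[\exp\big(2es\,\partial_\zeta-\eps e\,\partial_\zeta^2\big)\exp\Big(W(t+\zeta\cdot1)-\frac{\zeta^2}{4\eps e}\Big)\right]_{\zeta=0}.
\end{equation}
\end{thm}

Give $s,\zeta$ weight $1$, give $\eps,t$ weight $2$, and give $q$ weight $3$. Every term of $W(t+\zeta\cdot 1)-\zeta^2/4\eps e$ has positive weight, so each coefficient of \eqref{eq:main} is a finite sum over connected graphs. Written as a normalized formal Gaussian integral, \eqref{eq:main} is the Laplace transform
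$$\exp F^o(t,s)=\exp\Big(\frac{es^2}{\eps}\Big)\int d\zeta\ \exp\Big(-\frac{s\zeta}{\eps}\Big)\,\frac{\exp F^c(t+\zeta\cdot1+\eps b)}{\exp F^c(t+\zeta\cdot1)}\,.$$
This has the same shape as Buryak's formula for the point \cite{Bu}. Individual graphs have poles in the $w_i$. By Theorem \ref{thm:poly}, all of these poles cancel.

\subsection{Special cases and explicit values}
Let $\overline{\mathrm{OGW}}_{d,k}$ be the disk invariants of Solomon and Tukachinsky \cite{ST}. We take the powers $\Gamma_j$ of the Fubini-Study form as the lifts of $H^j$ required in their definition, and the relative spin structure for which $\overline{\mathrm{OGW}}_{1,2}=2$. For $n=3$ these invariants recover Welschinger's.

\begin{thm}\label{thm:ST}
For $n\geq3$ and $w_1=\dots=w_m=0$,
$$\br{\tau_0(H^{j_1})\cdots\tau_0(H^{j_l})\,\sigma^k}_{0,d}=(-1)^k\,\overline{\mathrm{OGW}}_{d,k}(\Gamma_{j_1},\dots,\Gamma_{j_l}).$$
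\end{thm}

For $n=1$ our descendent classes differ from those of \cite{BNPT}, because the inserted points are not forgotten. Proposition \ref{prop:P1} gives the exact relation. It also yields the vanishing predicted there for the graph sum in which all boundary types are combined.

\begin{ex}
Let $n=3$ and $t=0$, and put
$$g_1(s)=2\,\frac{\cosh w_2s-\cosh w_1s}{w_2^2-w_1^2},\qquad g_2(s)=\frac{\cosh2w_2s-\cosh2w_1s}{2e(w_2^2-w_1^2)}.$$
The coefficients of $\eps^{-1}q$, $\eps^{-1}q^2$ and $\eps^0q^2$ in \eqref{eq:main} are
$$g_1=s^2+\cdots,\qquad g_2-\frac{(g_1')^2}{4e}=-\frac{es^6}{36}+\cdots,\qquad\frac{(g_1'')^2-eg_2''-2}{16e^2}=\frac{s^4}{16}+\cdots.$$
Hence $\br{\sigma^2}_{0,1}=2$, $\br{\sigma^4}_{0,2}=0$ and $\br{\sigma^4}_{1,2}=\frac32$. Similarly $\br{\sigma^6}_{0,3}=-2$ and $\br{\sigma^2}_{2,1}=\frac1{12}$.
\end{ex}

\subsection{Structure of the paper}
Section \ref{sec:moduli} constructs the moduli spaces and the invariants. Only finite-dimensional charts are used, and no gluing analysis is needed. Section \ref{sec:loc} proves a fixed-point formula and evaluates its terms. The main theorems are deduced in Section \ref{sec:proofs}. Orientations are treated in Section \ref{sec:or}.

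\section{Moduli of linked maps and descendent integrals}\label{sec:moduli}
We first define the domains and identify their boundary faces in pairs. We then build charts for the spaces of maps, join the charts by collars, and integrate.

\subsection{Bordered curves}
A \emph{bordered curve} is a prestable complex curve $C$, possibly disconnected, with an antiholomorphic involution and a closed subset $\Sigma$ such that $\Sigma\cup\overline\Sigma=C$ and $\Sigma\cap\overline\Sigma=C^\R$. A real node is \emph{standard} if its branches are real, and \emph{exceptional} if they are conjugate. An exceptional node is a contracted boundary. The half $\Sigma$ persists for exactly one sign of the smoothing parameter of a real node, and we call that sign positive.

A \emph{real line bundle} $\LL$ is a line bundle on $C$ with a lift of the involution. At a real point $x$, the symbol $\LL_x$ will mean the real fiber. The triples $(C,\Sigma,\LL)$ form a smooth stack with corners $\BB$. Its charts are the real loci of versal deformations of $(C,\LL)$, with the smoothing parameters of the real nodes nonnegative.

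\subsection{Linked curves}
\begin{defn}\label{def:linked}
A \emph{linked curve} is an object of $\BB$ with the following data.
\begin{enumerate}[(i)]
\item Distinct nonsingular points of $\Sigma$: interior \emph{markings} $z_1,\dots,z_l$ and a finite set of \emph{ends}. An end on $\partial\Sigma$ is a \emph{boundary end}. Each interior end is declared \emph{free} or \emph{exceptional}.
\item A partition of the ends into \emph{links}. There are $k$ labeled \emph{legs}, each consisting of one non-exceptional end. The other non-exceptional ends are grouped in unordered pairs, called \emph{wavy edges}. Each exceptional end forms a \emph{wavy half-edge}.
\item For each link $J$, a real line $\ell_J$ and a nonnegative element $\rho_J\in\ell_J^{\otimes2}$. For a leg, $(\ell_J,\rho_J)$ is fixed to be $(\R,1)$.
\item For each end $x\in J$, an $\R$-linear map $\lambda_x:\LL_x\to\ell_J$, which is zero if $x$ is free.
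\end{enumerate}
For a connected component $v$ of $\Sigma$, let $C_v$ be its double and $d_v=\deg\LL|_{C_v}$. Let $l_v$ be its number of markings, $k_v$ its number of non-exceptional ends, and
$$g_v=1-\chi(\OO_{C_v})+\#\{\text{exceptional ends on }v\}.$$
We require:
\begin{enumerate}[(a)]
\item If $\rho_J=0$, then $\lambda_x\neq0$ for every $x\in J$.
\item $\LL$ has nonnegative degree on every irreducible component of $C$. The components of degree zero are stable, where the markings, the ends and their conjugates count as special points.
\item Every $v$ contains a real point or an exceptional end, and $2g_v-2+k_v+2l_v+3d_v>0$.
\item $\Sigma$ becomes connected when the two ends of each wavy edge are identified.
\end{enumerate}
The \emph{degree} is $d=\deg\LL$, and the \emph{genus} is $g=1-\chi(\OO_C)+\#\{\text{wavy edges and half-edges}\}$.
\end{defn}

Fix $g,k,l,d$, and let $\PP$ be the stack of linked curves. It is smooth with corners. The positive integers in (c) add up to $2g-2+k+2l+3d$, so there are finitely many topological types. The boundary faces of $\PP$ are given by a real node or by a link with $\rho_J=0$. A \emph{wall} is a face $\rho_J=0$, or an interior hypersurface $\lambda_x=0$ with $x$ a boundary end.

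\subsection{Opening a real node}
A real node is \emph{special} if it cuts off a disk of degree zero whose only other special point is one free end. We \emph{open} a real node $\nu$ as follows.
\begin{enumerate}[\textbullet]
\item If $\nu$ is special, delete the disk, and replace its free end by a boundary end $x$ at $\nu$ with $\lambda_x=0$.
\item Otherwise, normalize $C$ at $\nu$. The preimages of $\nu$ in the half form a new link $J$, which is a wavy edge if $\nu$ is standard and a wavy half-edge if $\nu$ is exceptional. Put $\ell_J=\big(\bigoplus_{x\in J}\LL_x\big)/\LL_\nu$, let the $\lambda_x$ be the quotient maps, and set $\rho_J=0$.
\end{enumerate}

\begin{lem}\label{lem:open}
Opening is an isomorphism from the stack of linked curves with a chosen real node to the stack of linked curves lying on a chosen wall. Openings of different nodes commute.
\end{lem}
\begin{proof}
Opening preserves $g,k,l,d$ and conditions (a), (b), (d). The numbers in (c) change only when $\nu$ is a standard separating node which is not special. A side of $\nu$ could violate (c) only if $g_v=l_v=d_v=0$ and it has at most one end besides the new one. By (b) it would then be a disk with one free end, and $\nu$ would be special.

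Conversely, a link with $\rho_J=0$ is glued to a node $\nu$, with $\LL_\nu=\ker\sum\lambda_x$. This node is not special, since a degree zero disk carrying just one free end and one boundary end violates (c). A boundary end with $\lambda_x=0$ is replaced by a disk with one free end, which has no moduli and no automorphisms. These operations invert opening.

Finally, the disk cut off by a special node has no other node. Opening another node therefore does not change it, and opening creates no new disk of this kind. So openings commute.
\end{proof}

The next statement is proved in Section \ref{sec:or}.

\begin{prop}\label{prop:or}
The complement of the walls in $\PP$ has an orientation for which opening reverses the boundary orientations. For a wall $\lambda_x=0$ this holds for the boundary orientation induced from either side.
\end{prop}

\subsection{Linked maps}
Write $\ell=\bigoplus_J\ell_J$. Tensor products with $V$ are taken over $\R$. For a real section $f$ of $\LL\otimes V$, put
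$$\lambda(f)=\Big(\sum_{x\in J}\lambda_xf(x)\Big)_J\in\ell\otimes V.$$

\begin{defn}
A \emph{linked map} is a linked curve with a nowhere vanishing section $f\in H^0(C,\LL)^\R\otimes V$ such that $\lambda(f)=0$. The space of linked maps is denoted $\MM=\MM_{g,k,l}(d)$.
\end{defn}

The section $f$ defines a stable map $[f]:(\Sigma,\partial\Sigma)\to(X,L)$, and the spaces of such maps are compact \cite{Liu}. Since $f$ has no zeros, the $\lambda_x$ of one link are all zero or all nonzero, and those of the legs are zero. On $\MM$, condition (a) therefore only says that $\rho_J$ and the $\lambda_x$ do not all vanish. So the data of each link vary in a compact set, and $\MM$ is compact.

\begin{rmk}
If equivariance is ignored, the equation of a leg can be deformed to $\lambda_xf(x)=v\neq0$. This forces $x$ to be a boundary point mapped to $[v]\in L$, and it determines $\lambda_x$. In this sense a leg is a boundary marking with a point constraint.
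\end{rmk}

\subsection{Charts and collars}
Every linked curve carries a canonical real vector bundle $F$ with a subbundle $\OO_C\subset F$. On a connected component of $C$ which is rational with at most two special points, put $F=\OO$. Since $(g,k,l)\ne(1,0,0)$, every other connected component has a stabilization $\mathrm{st}$ as a pointed curve. Let $\mathcal H$ be the cube of the log dualizing sheaf of the stabilization, and put
$$F=\mathrm{st}^*\mathrm{Hom}(H^0(\mathcal H),\mathcal H),$$
with $\OO\subset F$ spanned by the evaluation map. On each connected subcurve of arithmetic genus $p$, the bundle $\LL\otimes\mathrm{st}^*\mathcal H$ has degree greater than $2p-2$. Serre duality gives
\begin{equation}\label{eq:H1}
H^1(C,\LL\otimes F)=0.
\end{equation}
Choose Hermitian metrics on these bundles over the universal stable curves, invariant under conjugation and relabeling. Orthogonal projection is then a smooth real retraction $\pi:F\to\OO$.

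The bundles $F$ on the two sides of an opening need not agree. We interpolate between them over cubes, in the manner of \cite{HH}. Let $\PP_c$ be the stack of linked curves with a set $A$ of $c$ real nodes and a point $r\in[0,1]^A$. For $S\subset A$ put
$$\mu_S=\prod_{\nu\in S}r_\nu\prod_{\nu\in A\setminus S}(1-r_\nu),\qquad\text{so that}\quad\sum_S\mu_S=1.$$
Take the bundle $F$ of the curve opened at $S$. Pull it back along the contraction of the deleted disks, and push it forward along the normalization. The result is a sheaf $\FF_S\supset\OO_C$ on $C$. We write $\QQ_S=\FF_S/\OO_C$, and $\pi_S$ for the retraction, which is defined on the partial normalization. Set
$$\FF=\Big(\bigoplus_S\FF_S\Big)\Big/\Big\{(u_S)\in\bigoplus_S\OO_C\ \Big|\ \sum_S\mu_Su_S=0\Big\}.$$
There is an exact sequence
\begin{equation}\label{eq:ext}
0\to\OO_C\to\FF\to\bigoplus_S\QQ_S\to0,
\end{equation}
with retraction $\pi=\sum\mu_S\pi_S$. These sheaves are flat over $\PP_c$. By \eqref{eq:H1}, $\LL\otimes\FF$ and $\LL\otimes\QQ_S$ have no $H^1$, so their real sections form vector bundles on $\PP_c$.

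Let $\TT_c$ parametrize a point of $\PP_c$ together with
$$\hat f\in H^0(\LL\otimes\FF)^\R\otimes V\qquad\text{and}\qquad v_S\in\ell\otimes V\quad(S\subset A),$$
such that $f=\pi\hat f$ vanishes nowhere and $\sum_S\mu_Sv_S=\lambda(f)$. This is an open subset of a vector bundle on $\PP_c$. It carries the bundles and sections
$$E_S=\big(H^0(\LL\otimes\QQ_S)^\R\oplus\ell\big)\otimes V,\qquad\kappa_S=(\text{image of }\hat f,\ v_S).$$
The torus acts through $V$. We have equivariant maps $\ev_i=[f(z_i)]:\TT_c\to X$ and cotangent line bundles $\mathbb L_i$ at the markings.

\begin{lem}\label{lem:chart}
$\TT_c$ is a Hausdorff orbifold with corners. The common zero locus $Z_c$ of the $\kappa_S$ is compact, and $Z_0=\MM$.
\end{lem}
\begin{proof}
By \eqref{eq:ext}, a point of $Z_c$ is a linked map with a choice of $A$ and $r$. This gives the second claim. Since $\TT_c$ is a smooth stack with corners, it remains to show that its diagonal is proper with finite fibers.

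Let $C^\circ$ be the curve opened at all of $A$. Each of its connected components maps to the product, over all $S$, of the stable curves used to define $\FF_S$ on that component. The formula for $\FF$ defines a vector bundle $F^\circ$ on this product. The section $\hat f$ induces a nowhere vanishing section of $\LL\otimes F^\circ\otimes V$. It therefore gives a holomorphic map to $\mathbb P(F^\circ\otimes V)$ which pulls $\OO(1)$ back to $\LL$. By condition (b) for $C^\circ$, this map is stable.

Now take two convergent sequences in $\TT_c$ and a sequence of isomorphisms between them. Stacks of stable curves and of stable maps have finite diagonal \cite{AV}, so a subsequence of the isomorphisms converges on the curves. It converges on $\LL$ because $f$ has no zeros, and on each $\ell_J$ by condition (a). The same three steps show that automorphism groups are finite.
\end{proof}

\begin{lem}\label{lem:faces}
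The face $r_\nu=0$ of $\TT_c$ is the total space of $\bigoplus_{S\ni\nu}E_S$ over the face of $\TT_{c-1}$ given by the real node $\nu$. The face $r_\nu=1$ is the total space of $\bigoplus_{S\not\ni\nu}E_S$ over the wall of $\TT_{c-1}$ obtained by opening $\nu$. In both cases $\kappa_S$ is tautological for the displayed summands. The other pairs $(E_S,\kappa_S)$, the maps $\ev_i$ and the bundles $\mathbb L_i$ are pulled back from $\TT_{c-1}$.
\end{lem}
\begin{proof}
The displayed summands have $\mu_S=0$. For them, $\QQ_S$ splits off $\FF$ and $v_S$ is unconstrained. This proves the first claim. It also proves the second for special $\nu$, since sections are unchanged by pullback along the contraction of a disk.

Suppose $\nu$ is not special, and let $J$ be the new link. For $S\ni\nu$, apply $\pi_S$ and take the jump across $\nu$. This splits $H^0(\LL\otimes\QQ_S)^\R$ as the sum of $\ell_J$ and the corresponding space on the opened curve. Once the displayed summands are removed, $\hat f$ is the same as a section on the opened curve together with jumps $v_{S,J}\in\ell_J\otimes V$ satisfying
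$$\sum_S\mu_Sv_{S,J}=\sum_{x\in J}\lambda_xf(x).$$
This is the $J$-component of the equation defining $\TT_{c-1}$.
\end{proof}

We orient $\PP_c$ as an outer collar of $\PP$, with $r_\nu$ continuing the negative of the smoothing parameter. The complex structure of $V$ orients the fibers of $\TT_c\to\PP_c$ and the bundles $E_S$.

\subsection{Coherent forms and descendent integrals}
We use the Cartan model, with differential $D$. A collection $\beta=(\beta_c)$ of equivariant forms on the $\TT_c$ is \emph{coherent} if, on each face $r_\nu\in\{0,1\}$, the form $\beta_c$ is the pullback of $\beta_{c-1}$. Coherent connections on $\mathbb L_i$ are defined in the same way. So are coherent metrics and metric connections on the $E_S$, with the condition imposed only on the faces where $E_S$ is pulled back.

\begin{lem}\label{lem:extend}
Invariant forms, metrics and connections on $\TT_0$ extend to coherent invariant collections.
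\end{lem}
\begin{proof}
We use induction on $c$. On the intersection of two faces, both prescribed values are pulled back from $\TT_{c-2}$. They agree because openings commute. Extend locally by inclusion-exclusion over the faces, patch with a partition of unity, and average over $T$. Metrics are extended before their connections.
\end{proof}

Fix coherent metrics and connections, and relatively compact invariant neighborhoods $U_c$ of $Z_c$. For large $c$ we take $U_c=Z_c=\emptyset$. For small $\delta>0$ the sets
$$N_c=\{u\in U_c\mid|\kappa_S(u)|\le\delta\text{ for all }S\}$$
are compact, and they shrink to $Z_c$ as $\delta\to0$. In particular, two choices of $U_c$ give the same $N_c$ when $\delta$ is small. The metric and connection determine an equivariant Thom form of $E_S$ supported in the $\delta$-disk bundle, compatibly with pullback \cite{GS}. Let $\Theta_c$ be the product of the pullbacks of these forms by the $\kappa_S$, extended by zero outside $U_c$.

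On a face as in Lemma \ref{lem:faces}, we may replace $U_c$ by a fixed disk bundle over $U_{c-1}$. The tautological factors of $\Theta_c$ have degree equal to the fiber dimension, and they integrate to $1$ on each fiber. Hence
\begin{equation}\label{eq:push}
\text{the fiber integral of }\Theta_c|_{\text{face}}\text{ is the restriction of }\Theta_{c-1}.
\end{equation}
Let $\fr$ denote the number of free ends. For a coherent form $\beta$, define
$$\int_\MM\beta=\sum_{c\geq0}\int_{\TT_c}2^{\fr}\,\beta_c\,\Theta_c\ \in\R[w_1,\dots,w_m].$$

\begin{prop}\label{prop:stokes}
For every coherent form $\beta$, we have $\int_\MM D\beta=0$.
\end{prop}
\begin{proof}
Cut each $\TT_c$ along the walls $\lambda_x=0$, and apply Stokes' theorem and \eqref{eq:push}. The faces of $\TT_c$ given by real nodes outside $A$ cancel the faces $r_\nu=0$ of $\TT_{c+1}$. By Proposition \ref{prop:or}, the walls of $\TT_c$ cancel the faces $r_\nu=1$ of $\TT_{c+1}$. The weights match: a wall $\lambda_x=0$ is counted once from each side, and the corresponding face has one more free end.
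\end{proof}

\begin{defn}
The \emph{open descendent integral} \eqref{eq:inv} is $\int_\MM\prod\psi_i^{a_i}\ev_i^*\gamma_i$. Here $\psi_i$ is the equivariant Chern form of a coherent connection on $\mathbb L_i$, and $\gamma_i$ is represented by a closed equivariant form.
\end{defn}

\section{Fixed-point localization for coherent forms}\label{sec:loc}
\subsection{The fixed loci}
The tangent weights at each $p_\alpha$ are pairwise independent, so the invariant irreducible curves in $X$ are the coordinate lines. A $T$-fixed linked map sends its nodes, markings and ends to fixed points of $X$, which avoid $L$. It therefore has no real nodes and no boundary ends. At an exceptional end $\lambda_x=0$, since otherwise $[f(x)]\in L$. It follows that all $\rho_J$ are positive. In particular, $Z_c$ has no fixed points for $c\geq1$, and the fixed points of $Z_0$ avoid all faces and walls.

Each connected component of a fixed map is obtained from a fixed closed stable map $C_0\to X$ by attaching $h\geq0$ disks at their centers. A disk of \emph{type} $(\alpha,d)$ is the degree $d$ cover, branched at $p_\alpha$, of a half of the line through $p_\alpha$ and $p_{-\alpha}$. The tangent weight at its center is $\omega=2\alpha/d$. We allow $C_0$ to be a point. This covers a single disk, with or without a special point at its center, and two disks joined at their centers.

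\subsection{The fixed-point formula}
The \emph{virtual tangent space} at a point of $\MM$ is $T\TT_0-E_\emptyset$. At a fixed point, \eqref{eq:ext} and the Euler sequence identify it with
\begin{equation}\label{eq:vt}
\big(\mathrm{Def}-\mathrm{Aut}\big)(C,\text{special points})^\R+R\Gamma(C,[f]^*TX)^\R+\sum_{x\text{ exceptional}}\LL_x^*-\ell\otimes V.
\end{equation}
Let $N^{\mathrm{vir}}$ be its moving part.

\begin{prop}\label{prop:loc}
If $\beta$ is coherent and $D\beta=0$, then
$$\int_\MM\beta=\int_{\MM^T}\frac{2^{\fr}\,\beta_0}{e_T(N^{\mathrm{vir}})}.$$
\end{prop}
\begin{proof}
Evaluate all forms at an element $\xi$ of the Lie algebra which generates a dense subgroup of $T$. For small $\delta$, the vector field $\xi$ has no zeros on $N_c$ for $c\geq1$, and none on the faces and walls in $N_0$.

Let $\theta_0$ be the $1$-form dual to $\xi$ for an invariant metric on $\TT_0$. Extend it coherently so that $\theta_c(\xi)>0$ on $N_c$ for $c\geq1$. This is possible because the extension of Lemma \ref{lem:extend} is positive near the faces, and elsewhere it can be patched with a metric dual of $\xi$. Then $Q=\theta/D\theta$ satisfies $DQ=1$ near the $N_c$, away from the fixed locus.

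Let $\chi$ be a coherent invariant function which vanishes near the fixed locus in $N_0$, and equals $1$ near the faces and walls in $N_0$ and near $N_c$ for $c\geq1$. Proposition \ref{prop:stokes}, applied to $\chi Q\beta$, gives
$$\int_\MM\beta=\int_{\TT_0}2^{\fr}\big(1-D(\chi Q)\big)\beta_0\,\Theta_0.$$
The integrand is closed, and its support is compact and disjoint from the faces and walls. The usual localization theorem \cite{AB,Me} reduces the integral to $\TT_0^T$.

On $\TT_0^T$ the section $\kappa_\emptyset$ takes values in the fixed part of $E_\emptyset$. The cokernel of its derivative is built from subquotients of $H^1([f]^*TX)^\R$ and $\ell\otimes V$. The weights of the first space are tangent weights of $X$, by the normalization sequence. The weights of the second are the $w_i$. So the cokernel has no fixed part, and $\MM^T$ is cut out transversally in $\TT_0^T$. Hence $\Theta_0$ restricts to the Poincar\'e dual of $\MM^T$ times the Euler class of the moving part of $E_\emptyset$. This gives the formula.
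\end{proof}

\subsection{Fixed-point contributions}\label{subsec:contr}
The orientation of Section \ref{sec:or} includes a sign $\eta_1$ for each wavy edge and a sign $\eta_2$ for each wavy half-edge. These two signs do not depend on $m,g,k,l,d$. We will determine them in Section \ref{subsec:mainproof}.

We first treat the links. By \eqref{eq:vt}, each link contributes the Euler class $e$ of $\ell_J\otimes V$, and each exceptional end contributes $1/c_1(\LL_x^*)=-1/H$. Each free end has weight $2$. Each wavy edge or half-edge has the automorphism $-1$ of $\ell_J$, which gives a factor $\frac12$. The total factors are
\begin{equation}\label{eq:weights}
\text{leg: }2e,\qquad\text{wavy edge: }2\eta_1e,\qquad\text{wavy half-edge: }-\eta_2\frac{e}{2H}.
\end{equation}
A free end carries no further insertion, so it acts as a marking with the class $1$.

The first two terms of \eqref{eq:vt} form the virtual tangent space of a bordered stable map. We compute them with the normalization sequence, as in \cite{KL,PSW,FL}. By Lemma \ref{lem:fixedor}, a disk of type $(\alpha,d)$ contributes $D_{\alpha,d}$, including the factor $1/d$ for its automorphisms. A special point at its center gives a further factor $1/\omega$. A node joining it to a curve $C_0$ gives $1/(\omega-\psi)$ for the smoothing and $\phi_\alpha$ for the matching condition. What remains is the closed virtual normal bundle of $C_0\to X$. By the same lemma, if $C_0$ has genus $g_0$ and degree $d_0$, the overall sign is
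\begin{equation}\label{eq:sign}
(-1)^{(m-1)(g_0-1+h)+md_0}.
\end{equation}

By the virtual localization formula \cite{GP}, the sum over all fixed $C_0\to X$ is a closed invariant. It has one insertion
$$(-1)^{m-1}D_{\alpha,d}\,\frac{\phi_\alpha}{\omega(\omega-\psi)}$$
for each disk, and it carries the sign used in $F^c$. When $C_0$ is a point, the same factors give \eqref{eq:unstable}.

\section{Proofs of the main theorems}\label{sec:proofs}
\subsection{The formula in all genera}\label{subsec:mainproof}
\begin{proof}[Proof of Theorem \ref{thm:poly}]
We have
$$\dim\TT_c-\sum_S\operatorname{rk}E_S=(n-3)(1-g)+(n+1)d+2l-(n-1)k.$$
So \eqref{eq:inv} is by construction a real polynomial of the stated degree. Proposition \ref{prop:loc} and Section \ref{subsec:contr} show that it is independent of the choices and has rational coefficients.
\end{proof}

\begin{lem}\label{lem:eta}
We have $\eta_1=\eta_2=-1$.
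\end{lem}
\begin{proof}
We compute two invariants with $g=l=0$ and $d=2$. Both vanish by Theorem \ref{thm:poly}.

Take $m=1$, $k=0$, and write $w=w_1$. The two disks of degree $2$ contribute $2D_{w,2}=1/2w$. Pairs of degree $1$ disks joined by a wavy edge contribute $0$, since $\sum_\alpha D_{\alpha,1}/2\alpha=0$. As $e/2H=H/2w$, the sphere of degree $1$ with an exceptional end contributes $\eta_2/2w$. Hence $\eta_2=-1$.

Take $m=2$, $k=2$. For $\{i,j\}=\{1,2\}$ we have $D_{\pm w_i,1}=1/(w_j^2-w_i^2)$ and $D_{\alpha,2}=D_{\alpha,1}/4e$. Closed components contribute $0$ by the string equation. The disks of degree $2$ contribute
$$(2e)^2\sum_\alpha D_{\alpha,2}/\alpha^2=2/e.$$
A pair of degree $1$ disks contributes only if each carries one leg, by the symmetry $\alpha\mapsto-\alpha$. These pairs give
$$2\eta_1e\,(2e)^2\Big(\sum_\alpha D_{\alpha,1}/4\alpha^2\Big)^2=2\eta_1/e.$$
Hence $\eta_1=-1$.
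\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Give a connected component $v$ of a fixed map the weight $\eps^{g_v-1}q^{d_v}$, and record its free ends by the variable $\zeta$. If $v$ has $h$ disks and $h'$ exceptional ends, then $g_v-1=2g_0-2+h+h'$. By Section \ref{subsec:contr} and Lemma \ref{lem:eta}, the disks and the exceptional ends together produce the shift by $\eps b$ in \eqref{eq:b}.

The first part of condition (c) says that $h+h'\geq1$, which accounts for the subtraction of $F^c(t)$. The inequality in (c) removes exactly one further term, the contracted sphere with one exceptional end and two free ends. The residue theorem gives $\int_XH^{-1}=(-1)^{m-1}e^{-2}$, so this term equals
$$(-1)^{m-1}\frac{\zeta^2}{2\eps}\int_X\frac{e}{2H}=\frac{\zeta^2}{4\eps e}.$$
The generating series of connected components is therefore $W(t+\zeta\cdot1)-\zeta^2/4\eps e$.

It remains to group the free ends into legs and wavy edges. We have $g-1=\sum_v(g_v-1)+\#\{\text{wavy edges}\}$. By \eqref{eq:weights}, a leg has weight $2es$ and a wavy edge has weight $-2\eps e$. By Wick's formula, the sum over all groupings is produced by the operator $\exp(2es\partial_\zeta-\eps e\partial_\zeta^2)$ at $\zeta=0$. The logarithm imposes condition (d).
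\end{proof}

\subsection{Agreement in genus $0$}
\begin{proof}[Proof of Theorem \ref{thm:ST}]
Restrict $t$ to primary insertions. Let $\Phi(t)$ and $F^o_0(t,s)$ be the coefficients of $\eps^{-1}$ in $W$ and $F^o$. Subscripts will denote derivatives, and $*$ is the big quantum product with Novikov variable $(-1)^mq^2$. The closed WDVV equation for the insertions $b,1,x,y$, where $x,y\in H_T^*(X)$, gives
\begin{equation}\label{eq:lin}
\Phi_{xy}=\Phi_{1,x*y}.
\end{equation}
The tree part of \eqref{eq:main} says that $\Omega=F^o_0-es^2$ is the critical value in $\zeta$ of $\Phi(t+\zeta\cdot1)-s\zeta$. Hence
$$\Omega_{ss}=-\frac1{\Phi_{11}},\qquad\Omega_{xs}=\frac{\Phi_{x1}}{\Phi_{11}},\qquad\Omega_{xy}=\Phi_{xy}-\frac{\Phi_{x1}\Phi_{y1}}{\Phi_{11}}.$$
Substituting \eqref{eq:lin}, we obtain the open WDVV equations
\begin{align}
\Omega_{x*y,s}+\Omega_{xy}\Omega_{ss}&=\Omega_{xs}\Omega_{ys},\label{eq:A}\\
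\Omega_{x*y,x'}+\Omega_{xy}\Omega_{x's}&=\Omega_{x'*y,x}+\Omega_{x'y}\Omega_{xs}.\label{eq:B}
\end{align}

Shifting $\zeta$ shows that $\Omega_1=s$. The closed divisor equation gives $(\partial_H-\frac12q\partial_q)\Omega=(-1)^{m-1}\frac e2\int_Xt$. If $t^0$ is the coefficient of $1$ in $t$, the degree zero part of $\Phi$ is $(t^0)^2/4e$ plus $e$ times a polynomial. So at $w=0$ we have
\begin{equation}\label{eq:axioms}
\Omega_1=s,\qquad\Omega_H=\tfrac12q\partial_q\Omega,\qquad\Omega|_{q=0}=st^0.
\end{equation}
Also $\br{\sigma^2}_{0,1}=2e^2\sum_iw_i^{-2}\prod_{j\neq i}(w_j^2-w_i^2)^{-1}=2$.

By \cite{ST}, the generating series of the $(-1)^k\overline{\mathrm{OGW}}_{d,k}$ satisfies \eqref{eq:A}, \eqref{eq:B}, \eqref{eq:axioms} and the same dimension constraint. We recall why these properties determine the series from $\br{\sigma^2}_{0,1}=2$, by induction on $d$.

Equation \eqref{eq:B} with $y=H$ moves a factor $H$ from one insertion to another, modulo invariants of lower degree. By \eqref{eq:axioms} we may therefore assume that there is no interior insertion, or a single insertion $H^j$ with $j\geq2$. In the latter case, if $k\geq1$, use \eqref{eq:A} with $x=H^{j-1}$ and $y=H$. If $k=0$, the dimension constraint leaves only $\br{\tau_0(H^n)}_{0,1}$.

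Finally take \eqref{eq:A} with $x=H^n$, $y=H$ and $t=0$. In degree $2$ it gives $\br{\tau_0(H^n)}_{0,1}=(-1)^{m-1}$. In degree $d+1\geq3$ it expresses $\br{\tau_0(H^n)}_{0,1}\br{\sigma^k}_{0,d}$ through invariants already determined.
\end{proof}

\subsection{The case of $\CP^1$}
Let $m=1$ and $u=w_1$. Let $\tilde t$ be a stationary insertion, that is, a series in $z$ with coefficients spanned by $\phi_u,\phi_{-u}$. Let $b_\zeta$ be the sum over disks in \eqref{eq:b}, with the term $(\alpha,d)$ multiplied by $\exp(d\zeta/2\alpha)$. Put
$$B=F^c(\tilde t+\eps b_\zeta)\big|_{q\mapsto q\exp(\eps/4u)}-F^c(\tilde t),\qquad Z=\Big[\exp(-\eps u\,\partial_\zeta^2)\exp B\Big]_{\zeta=2us}.$$
Consider a fixed map whose disks have signed boundary degrees $\delta_j$ and whose closed part has degree $d_0$. In $Z$, its contribution is multiplied by the exponential of
$$s\sum_j\delta_j+\frac{\eps}{2u}\Big(d_0-\sum_{i<j}\delta_i\delta_j-\sum_j\binom{|\delta_j|}2\Big),$$
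with the terms containing a purely closed component removed. The terms of the bracket are the half-edge and edge weights of \cite[\S5.4]{BNPT}. So $\log Z$ is the graph sum described there, with the degree $(d^+,d^-)$ part multiplied by $(-1)^{d^-}q^{d^++d^-}\exp\big(s(d^+-d^-)\big)$. In genus $0$ that sum computes the disk invariants of \cite{BNPT}. In higher genus it is announced there to be the sum of the conjectural invariants over all boundary types.

\begin{prop}\label{prop:P1}
Up to a factor depending only on $q$ and $u$, the series $Z$ is obtained from $\exp F^o$ by a differential operator with coefficients polynomial in $u$. Consequently, every coefficient of $\log Z$ with at least one marking lies in $\Q[u]$, and vanishes in the underdetermined cases.
\end{prop}
\begin{proof}
Put $a=\zeta+\eps H/2u$. It acts on $\phi_{\pm u}$ as $\zeta\pm\eps/2$. Let $t=[\exp(-a/z)\tilde t\,]_+$, where $[\ ]_+$ discards negative powers of $z$. Remove the insertions of $a$ from $W(t+\zeta\cdot1)$ by the closed string and divisor equations. This gives
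$$W(t+\zeta\cdot1)=B+F^c(\tilde t)-F^c(t+\zeta\cdot1)+P,$$
where $P$ collects the degree zero terms which become unstable. The terms of $P$ containing $t$ are polynomial in $u$, because $t$ is stationary. The others add up to
$$\frac1{6\eps^2}\int_Xa^3-\frac1{24}\int_Xa=\frac{\zeta^2}{4\eps u}.$$
Thus $\exp B$ is obtained from $\exp\big(W(t+\zeta\cdot1)-\zeta^2/4\eps u\big)$ by a substitution and a multiplication, both with coefficients in $\Q[u]$. Under the transform in \eqref{eq:main}, multiplication by $\zeta$ becomes $2us-\eps\partial_s$. This proves the first claim, and the second follows from Theorem \ref{thm:poly}. The dependence on $s$ separates the degrees $(d^+,d^-)$.
\end{proof}

\section{Canonical orientations and their properties}\label{sec:or}
We orient $\BB$ by comparing its tangent complex with two copies of the cohomology of $\OO_C$. A related doubling is used in \cite{GZ}. We then study this orientation at real nodes and at fixed points.

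\subsection{Definition of the orientation}
An \emph{orientation} of a real coherent sheaf $\GG$ will mean an orientation of $\det R\Gamma(C,\GG)^\R$. In a short exact sequence, orientations of two terms determine an orientation of the third. We use two rules.
\begin{enumerate}[(R1)]
\item If the support of $\GG$ avoids $C^\R$, then $R\Gamma(C,\GG)^\R=R\Gamma(\Sigma,\GG)$ has a complex orientation.
\item The sheaf $\GG\oplus\GG$ has the complex orientation of $R\Gamma(C,\GG)^\R\otimes_\R\C$.
\end{enumerate}
Each rule is compatible with exact sequences and involves only spaces of even dimension.

Let $K$ be the dualizing sheaf of $C$. The logarithmic tangent complex of $\BB$ is $R\Gamma(C,\mathrm{At})^\R[1]$, where the Atiyah sheaf $\mathrm{At}$ is an extension of $K^{-1}$ by $\OO$. Passing to logarithmic tangents does not affect orientations, since smoothing parameters are complex or positive. So orienting $\BB$ amounts to orienting $\OO\oplus K^{-1}$.

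Suppose $C$ has no real nodes. Choose a large conjugation-invariant effective divisor $\Delta$, supported at non-real nonsingular points and meeting every irreducible component. Choose a real section $\vartheta$ of $K(\Delta)$ which is positive on $\partial\Sigma$ and is not identically zero on any component. It exists by the Stone-Weierstrass theorem on the affine curve $C\setminus\Delta$. The inclusions
\begin{equation}\label{eq:incl}
\OO\oplus K^{-1}\xrightarrow{\ (1,\vartheta)\ }\OO\oplus\OO(\Delta)\longleftarrow\OO\oplus\OO
\end{equation}
have cokernels oriented by (R1), and the last sheaf is oriented by (R2). This orients $\OO\oplus K^{-1}$.

Enlarging $\Delta$ adds the same complex space to both cokernels. The admissible $\vartheta$ form a convex open set minus subspaces of real codimension at least $2$, hence a connected set. They also extend to nearby curves. We obtain a well-defined orientation $\mathfrak o$ of $\BB$, which extends to the faces by continuity. We remain free to replace $\mathfrak o$ by $(-1)^{\chi(\OO_C)}\mathfrak o$, and we fix this choice in Lemma \ref{lem:fixedor}.

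Away from the walls, trivialize $\ell_J$ so that $\rho_J=1$. We orient the fibers of $\PP\to\BB$ as follows. Interior points, and the covectors $\lambda_x\in\LL_x^*$ of exceptional ends, get their complex orientations. A boundary end with its covector gets $d|\lambda_x|\wedge dx$, where $dx$ orients $\partial\Sigma$. Finally, we multiply by $\eta_1$ for each wavy edge and by $\eta_2$ for each wavy half-edge, with $\eta_1,\eta_2$ chosen below.

\subsection{Induced orientation at a real node}
\begin{proof}[Proof of Proposition \ref{prop:or}]
A special node arises when a free end reaches $\partial\Sigma$. The induced orientation of its position is $dx$. On the wall $\lambda_x=0$, the orientation $d|\lambda_x|\wedge dx$ induces $-dx$ from both sides. This settles the special nodes.

For the other nodes, first take $\eta_1=\eta_2=1$. We claim that the ratio of the two boundary orientations depends only on whether the node $\nu$ is standard or exceptional. Opening $\nu$ creates one wavy edge or half-edge, so the claim gives a unique choice of $\eta_1,\eta_2$ for which both ratios are $-1$. To prove the claim we may assume that $\nu$ is the only real node.

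If $\nu$ is standard, choose local coordinates with $xy=\tau\geq0$ and $\Sigma=\{\operatorname{Im}x\geq0,\ \operatorname{Im}y\leq0\}$. Choose $\vartheta$ regular and positive along the boundary of the normalization. Extend it first along the locus $\tau=0$, keeping it regular at the two preimages of $\nu$, and then to all nearby curves. Near $\nu$,
$$\vartheta=(u_1x+u_2y)\,\frac{dx}x\qquad\text{with }u_1,u_2>0\text{ at }\nu.$$
This form is positive on the boundary for $\tau>0$. The part of the cokernel of $\vartheta$ near $\nu$ is free over the base, with basis $(1,x)$. For $\tau>0$ it is supported at two conjugate points, and the point in $\Sigma$ has $\operatorname{Im}x>0$. So $(1,x)$ is the orientation given by (R1). At $\tau=0$, the orientation $\mathfrak o$ is therefore still computed by \eqref{eq:incl}, with the cokernel at $\nu$ oriented by $(1,x)$.

If $\nu$ is exceptional, choose $\vartheta$ to generate $K$ at $\nu$, with the sign which makes it positive on the vanishing circle. Then \eqref{eq:incl} computes $\mathfrak o$ at $\tau=0$, with no cokernel at $\nu$.

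In both cases the same $\vartheta$ computes $\mathfrak o$ on the normalization. In the exceptional case we add the preimages of $\nu$ to $\Delta$. The diagram \eqref{eq:incl} for $C$ embeds in the pushforward of the diagram for the normalization, and the embeddings are isomorphisms away from $\nu$. The embedding of Atiyah sheaves is the one which identifies the face with the stack of normalized curves, equipped with the preimages of $\nu$ and the gluing parameter. On the wall, the gluing parameter is oriented by $d\log|\lambda_x/\lambda_y|$ or by $d\arg\lambda_x$, with a fixed sign.

Since (R1) and (R2) are compatible with exact sequences, the ratio we want is the ratio of two orientations of finite length quotients supported at $\nu$. It depends only on the germ of $(C,\Sigma,\vartheta)$ at $\nu$. For each type of node these germs form a connected family, and the claim follows.
\end{proof}

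\subsection{Induced orientation at a fixed point}
\begin{lem}\label{lem:fixedor}
The orientation $\mathfrak o$ can be normalized, independently of $m$, so that a disk of type $(\alpha,d)$ contributes $D_{\alpha,d}$. For a fixed map with $h$ disks attached to $C_0$, consider the orientation of the virtual tangent space given by the disk orientations and the complex orientation of all other terms. It differs from ours by the sign \eqref{eq:sign}.
\end{lem}
\begin{proof}
For a disk of type $(\alpha,d)$ with $\alpha=\pm w_i$, the virtual tangent space is
$$H^0(C,\LL)^\R\otimes V-\big(\R\oplus\mathfrak{sl}_2(\R)\big).$$
The first term is oriented by $V$ and has weights $w_j+\frac{d-2r}dw_i$, for $1\leq j\leq m$ and $0\le r\le d$. The orientation of the second term does not involve $\LL$ or $V$.

The only zero weight belongs to the complex line spanned by $f$. The scalars and the rotation of the disk map onto this line, to $f$ and to a real multiple of $\sqrt{-1}f$. The sign of that multiple is $\alpha/w_i$, up to a universal sign. The rest of $\mathfrak{sl}_2(\R)$ is the tangent plane at the center, which has weight $2\alpha/d$. So the inverse Euler class is, up to a universal sign, $2w_i/d$ divided by the product of the nonzero weights. Since $\chi(\OO_C)=1$ for a disk, we may normalize $\mathfrak o$ so that this sign is $+1$. Dividing by the $d$ automorphisms gives \eqref{eq:disk}.

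For a general fixed map, let $y_1,\dots,y_h\in C_0$ be the attaching points, and restrict all sheaves to the doubled disks. The remaining terms are complex vector spaces. Our orientation is their complex orientation, with two exceptions:
$$R\Gamma\Big(C_0,\OO\big(-\textstyle\sum y_j\big)\Big)\otimes_\R\C\qquad\text{and}\qquad R\Gamma\Big(C_0,\LL\big(-\textstyle\sum y_j\big)\Big)\otimes_\R V.$$
These are oriented by the complex structure of the second factor. For complex spaces $U,U'$, the two complex orientations of $U\otimes_\R U'$ differ by $(-1)^{\dim U\dim U'}$. The total sign is therefore
$$(-1)^{(1-g_0-h)+m(d_0+1-g_0-h)},$$
which equals \eqref{eq:sign}. When $C_0$ is a point, both first factors have virtual dimension $1-h$, and the same count applies.
\end{proof}

\end{document}
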